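# Unique group measure space decomposition beyond rigid actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ioana proved that if $\beta_1^{(2)}(\Gamma)>0$, then the II$_1$ factor of a rigid free ergodic p.m.p. action of $\Gamma$ has a unique group measure space Cartan subalgebra. We remove the rigidity assumption entirely when $\Gamma$ does not have the Haagerup property. For arbitrary $\Gamma$ with $\beta_1^{(2)}(\Gamma)>0$, we replace rigidity by weak rigidity, which answers a question of Ioana.

## 1. Introduction

Let $\Gamma\curvearrowright(X,\mu)$ be a free ergodic p.m.p. action of a countable group. Put $A=L^\infty(X)$ and $M=A\rtimes\Gamma$. A *group measure space (gms) Cartan subalgebra* of a II$_1$ factor $N$ is the subalgebra $L^\infty(Y)$ in a decomposition $N=L^\infty(Y)\rtimes\Lambda$ given by a free ergodic p.m.p. action. Uniqueness always means uniqueness up to unitary conjugacy.

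It is conjectured that $\beta_1^{(2)}(\Gamma)>0$ forces $A$ to be the unique Cartan subalgebra of $M$. This conjecture and its gms version are posed in [Io18, Problem I].

### Previous results

For groups with $\beta_1^{(2)}(\Gamma)>0$, the best results I know are the following.

* **Unique Cartan subalgebra, all actions.** This holds for weakly amenable $\Gamma$ (Popa–Vaes [PV14]). It also holds for groups with special structure, such as free products and many amalgams (Ioana [Io15]) and certain relatively hyperbolic groups (see [CTY26]).
* **Unique gms Cartan subalgebra, all actions.** This holds if $\Gamma$ has a nonamenable subgroup with relative property (T) (Chifan–Peterson [CP13]), or two commuting nonamenable subgroups (Vaes [Va13]).
* **Unique gms Cartan subalgebra, all groups.** This holds for rigid actions (Ioana [Io12a, Theorem 1]) and for compact actions (Ioana [Io12b], whose proof needs only weak compactness).
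* **Groups without the Haagerup property.** Uniqueness of the gms Cartan subalgebra also holds for solid actions, such as Bernoulli shifts [Io12a, Corollary 6.4]. For general actions, [Io12a, Theorem 6.1] restricts a second decomposition but does not exclude it.

There are also uniqueness results within the different class of weakly compact Cartan subalgebras [BIP21, Di22].

### New results

**Theorem.** *Let $\beta_1^{(2)}(\Gamma)>0$ and let $\Gamma\curvearrowright(X,\mu)$ be free, ergodic and p.m.p. Assume at least one of the following.*

* **(a)** *$\Gamma$ does not have the Haagerup property.*
* **(b)** *The action is weakly rigid: there is a von Neumann subalgebra $A_0\subset A$ with $A_0'\cap M=A$ such that $A_0\subset M$ has relative property (T).*
* **(c)** *There are a nonamenable subgroup $\Gamma_0<\Gamma$ and a $\Gamma_0$-invariant von Neumann subalgebra $A_0\subset A$ with $A_0'\cap M=A$ such that $\Gamma_0\curvearrowright A_0$ is weakly compact.*
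* **(d)** *Some nonamenable subgroup $\Gamma_0<\Gamma$ has infinite centralizer or, more generally, preserves under conjugation a mean on $\Gamma$ that vanishes on finite sets.*

*Then for every $s>0$, every gms Cartan subalgebra of $M^s$ is unitarily conjugate to $A^s$.*

Relative property (T) means that unital trace-preserving completely positive maps on $M$ that converge pointwise to the identity in $\|\cdot\|_2$ converge uniformly on the unit ball of $A_0$. Weak compactness is recalled in Section 7.

Ioana's Theorem 1 is the case $A_0=A$ of (b), and (b) answers the question in Remark (i) following that theorem. Among groups with $\beta_1^{(2)}>0$, part (a) extends the Chifan–Peterson theorem and contains [Io12a, Corollary 6.4]. It applies, for instance, as soon as $\Gamma$ contains $\mathbb Z^2\rtimes\mathrm{SL}_2(\mathbb Z)$ or does not embed coarsely into Hilbert space. Part (c) extends [Io12b] to all actions with a free compact quotient. Part (d) weakens Vaes's hypothesis.

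**Corollary.** *Let $\beta_1^{(2)}(\Gamma)>0$.*

1. *Every ergodic p.m.p. action of $\Gamma$ is a quotient of a free ergodic p.m.p. action whose II$_1$ factor has a unique gms Cartan subalgebra.*
2. *Suppose that $\Gamma$ does not have the Haagerup property. If $L^\infty(X)\rtimes\Gamma\cong L^\infty(Y)\rtimes\Lambda$ for free ergodic p.m.p. actions, then the actions are orbit equivalent, and $\beta_n^{(2)}(\Lambda)=\beta_n^{(2)}(\Gamma)$ for all $n$.*

I do not prove the full conjecture, and nothing is claimed about Cartan subalgebras that are not gms. By (a) and [PV14], a counterexample to the gms version would have to be a group that has the Haagerup property but is not weakly amenable.

### Method

Suppose that $M=B\rtimes\Lambda$ is a second decomposition. We use the transfer of rigidity of Popa–Vaes [PV10], a sharpening of a theorem of Chifan–Peterson, and Ioana's ultrapower argument. As in [Io12a, §6], the obstruction is an abelian subgroup $\Sigma<\Lambda$ such that $L\Sigma$ embeds into $A$.

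There are two new steps. First, finitely many cosets of such subgroups cover every subset of $\Lambda$ on which the deformation converges uniformly (Section 4). Second, such a subgroup acts on its ergodic components with discrete spectrum, and this prevents the fixed-point algebra $B^\Sigma$ from embedding into $A$ (Section 5). Each of (a)–(d) forces such an embedding.

## 2. Setting and quoted results

Replace $\Gamma\curvearrowright X$ by $\Gamma\times\mathbb Z/n\curvearrowright X\times\mathbb Z/n$, and $A_0$ by $A_0\otimes\mathbb C^n$. This preserves all hypotheses and replaces $M$ by $M_n(M)$. We may therefore assume $s\le1$ and write
$$N:=pMp=B\rtimes\Lambda,\qquad B=L^\infty(Y,\nu),$$
for a projection $p\in A$. The canonical unitaries are $u_g$ ($g\in\Gamma$) and $v_h$ ($h\in\Lambda$).

**Standing assumption.** *$B$ is not unitarily conjugate to $Ap$ in $N$.* We will show that each of (a)–(d) fails.

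### The deformation

Since $\beta_1^{(2)}(\Gamma)>0$, there is an unbounded cocycle $c:\Gamma\to\ell^2_{\mathbb R}\Gamma$ for the regular representation $\lambda$ [PT11]. We use Sinclair's deformation, as presented in [Io12a, §2].

Let $\mathcal D$ be the Gaussian algebra of $\ell^2_{\mathbb R}\Gamma$. It is generated by commuting unitaries $\omega(\xi)$ with $\omega(\xi+\eta)=\omega(\xi)\omega(\eta)$ and $\tau(\omega(\xi))=e^{-\|\xi\|^2}$. The Gaussian action $\sigma$ of $\Gamma$ on $\mathcal D$ is mixing. Define automorphisms of $\tilde M=(\mathcal D\bar\otimes A)\rtimes\Gamma$ by
$$\alpha_t|_{\mathcal D\bar\otimes A}=\mathrm{id},\qquad \alpha_t(u_g)=\omega(tc(g))u_g .$$
Put $\delta_t=(1-E_M)\circ\alpha_t$. For $x=\sum_g x_gu_g\in M$,
$$\|\alpha_t(x)-x\|_2^2=2\sum_g\big(1-e^{-t^2\|c(g)\|^2}\big)\|x_g\|_2^2\le2\|\delta_t(x)\|_2^2. \tag{1}$$
The left side is nondecreasing in $t\ge0$ and tends to $0$ as $t\to0$.

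For finite $F\subset\Gamma$, let $P_F$ be the projection of $L^2M$ onto $\bigoplus_{g\in F}L^2(A)u_g$. A bounded set $W\subset M$ is

* *$\alpha$-rigid* if $\sup_{x\in W}\|\alpha_t(x)-x\|_2\to0$ as $t\to0$;
* *tight* if $\sup_{x\in W}\|x-P_Fx\|_2\to0$ as $F\uparrow\Gamma$.

Both properties pass from $W$ to $yWz$ for fixed $y,z\in M$. For tightness, see [Va13, Lemma 2.3]. A subalgebra is $\alpha$-rigid if its unit ball is.

### Quoted results

We write $\prec$ for Popa's intertwining relation in $M$. By ergodicity, for $P\subset N$ the relations $A\prec P$ and $P\prec A$ are equivalent to $Ap\prec_NP$ and $P\prec_NAp$, respectively.

**(F1)** [Po06b, Theorem 2.1 and Corollary 2.3]. Let $P\subset eMe$ be generated by a group $\mathcal G$ of unitaries, and let $Q\subset fMf$. Then $P\prec Q$ means that there are a nonzero partial isometry $V\in M_{1,n}(eMf)$ and a normal $*$-homomorphism $\theta:P\to M_n(Q)$ with $xV=V\theta(x)$ for all $x\in P$. It fails exactly when some sequence $w_n\in\mathcal G$ satisfies $\|E_Q(yw_nz)\|_2\to0$ for all $y\in fM$ and $z\in Mf$. If it fails for finitely many algebras $Q$, one sequence works for all of them [Io12a, Remark 1.2].

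**(F2)** [Va08, Lemma 3.5]. If $P\prec Q$, then $Q'\cap fMf\prec P'\cap eMe$.

**(F3)** [Po06a, Theorem A.1]. If $B\prec A$, then $B$ and $Ap$ are unitarily conjugate. Hence $B\nprec A$.

**(F4)** [Io12a, Theorem 4.2], which uses $\beta_1^{(2)}(\Gamma)>0$. If $A\prec P$ for an amenable $P$ with $B\subset P\subset N$, then $B$ and $Ap$ are unitarily conjugate. Hence there is no such $P$.

**(F5)** Popa's spectral gap argument [Io12a, Lemma 2.2]. If $P\subset eMe$ has no amenable direct summand, then $P'\cap eMe$ is $\alpha$-rigid.

**(F6)** Peterson and Chifan–Peterson; see [Io12a, Theorem 2.3]. If $P\subset eMe$ is $\alpha$-rigid and $P\nprec A$, then $\mathcal N_{eMe}(P)''$ is $\alpha$-rigid.

**(F7)** [Io12a, Lemma 2.1]. Since $c$ is unbounded, no nonzero corner $eMe$ is $\alpha$-rigid.

**Lemma 2.1.**

1. *For every nonzero projection $q\in B$, the algebra $Bq$ is not $\alpha$-rigid.*
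2. *Let $Q\subset B$ be a unital von Neumann subalgebra, and let $\Gamma_1<\Gamma$ be a subgroup on which $c$ is bounded. If $Q\prec A\rtimes\Gamma_1$, then $Q\prec A$.*

*Proof.* (1) The algebra $Bq$ is Cartan in $qMq$, and $Bq\nprec A$. Apply (F6) and (F7).

(2) Suppose that $Q\nprec A$. Take $V$ and $\theta:Q\to M_n(A\rtimes\Gamma_1)$ as in (F1). Then $f=VV^*$ lies in $P:=Q'\cap N$.

By formula (1), $A\rtimes\Gamma_1$ is $\alpha$-rigid, and hence so is $Qf=V\theta(Q)V^*$. Since $Qf\nprec A$, (F6) shows that $fPf$ is $\alpha$-rigid.

Let $z$ be the central support of $f$ in $P$. Write $z=\sum_i w_iw_i^*$ with partial isometries $w_i\in P$ such that $w_i^*w_i\le f$. Approximating $z$ by finite partial sums shows that $Pz$ is $\alpha$-rigid. Since $B\subset P$ is maximal abelian, $z\in B$. This contradicts part (1). ∎

## 3. Two ultrapower lemmas

Let $\mathcal U$ be an ultrafilter on a countable set. Put $M_1=A^{\mathcal U}\vee M\subset M^{\mathcal U}$, so that $L^2M_1=\bigoplus_gL^2(A^{\mathcal U})u_g$. The maps $\alpha_t$ and $\delta_t$ extend coordinatewise to $\tilde M^{\mathcal U}$.

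The first lemma sharpens [CP13, Theorem 3.2], which gives only $E_{M_1}(v)\neq0$. Its proof follows the two steps of that theorem.

**Lemma 3.1.** *Let $v=(v_i)\in M^{\mathcal U}$ with $v_i\in\mathcal N_N(B)$. If $\|\alpha_t(v)-v\|_2\to0$ as $t\to0$, then $v\in M_1$. Consequently, every $\alpha$-rigid subset of $\mathcal N_N(B)$ is tight.*

*Proof.* Put $\tilde M_1=A^{\mathcal U}\vee\tilde M$. This algebra is $\alpha_t$-invariant, and each of $\mathcal DM_1$ and $M_1\mathcal D$ spans a dense subspace of $L^2\tilde M_1$. For $f\in\mathcal D$ and $x\in M_1$ we have $E_{M^{\mathcal U}}(fx)=\tau(f)x$. So $E_{M^{\mathcal U}}$ and $E_{\tilde M_1}$ commute, with product $E_{M_1}$. Since $\alpha_t$ commutes with $E_{\tilde M_1}$,
$$\|\alpha_t(w)-w\|_2\le\|\alpha_t(y)-y\|_2\qquad\text{if }y\in M^{\mathcal U}\text{ and }w=y-E_{M_1}(y). \tag{2}$$

*Step 1. If $w\in M^{\mathcal U}$ and $E_{M_1}(w)=0$, then $\langle w\zeta,\zeta'w\rangle=0$ for all $\zeta,\zeta'\in L^2\tilde M_1\ominus L^2M_1$.*

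By density, take $\zeta=fx$ and $\zeta'=x'f'$, where $x,x'\in M_1$ and $f,f'\in\mathcal D$ have trace zero. Write $x'^*w=(y_i)$ and $wx^*=(y_i')$, with Fourier coefficients $y_{i,g},y'_{i,g}\in A$. Then
$$\langle w\zeta,\zeta'w\rangle=\lim_{i\to\mathcal U}\sum_g\langle\sigma_g(f),f'\rangle\,\langle y_{i,g},y'_{i,g}\rangle .$$
Since $E_{M_1}(x'^*w)=0$, we have $\lim_{\mathcal U}\|y_{i,g}\|_2=0$ for each $g$. By mixing, $\langle\sigma_g(f),f'\rangle\to0$ as $g\to\infty$. The limit is therefore $0$, by Cauchy–Schwarz.

*Step 2. Let $w\in pM^{\mathcal U}p$ satisfy $E_{M_1}(w)=0$ and $\varepsilon(t):=\|\alpha_t(w)-w\|_2\to0$. Suppose that for each unitary $b\in B$ there is a unitary $b'\in pM_1p$ with $wb=b'w$. Then $w=0$.*

Applying $\alpha_t$ to $wb=b'w$ gives $\|w\alpha_t(b)-\alpha_t(b')w\|_2\le2\varepsilon(t)$. Applying $1-E_{M^{\mathcal U}}$ then gives
$$\|w\delta_t(b)-\delta_t(b')w\|_2\le2\varepsilon(t).$$
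The two terms are orthogonal by Step 1, so $\|w\delta_t(b)\|_2\le2\varepsilon(t)$.

The element $w^*w$ commutes with $B$. Hence $k=E_{\tilde M}(w^*w)=E_M(w^*w)$ lies in $B'\cap N=B$. Moreover, $\|k^{1/2}\delta_t(b)\|_2=\|w\delta_t(b)\|_2$.

If $w\ne0$, choose $\gamma>0$ and a nonzero projection $q\in B$ with $k\ge\gamma^2q$. For every unitary $b\in B$,
$$\|\delta_t(qb)\|_2\le\|\alpha_t(q)-q\|_2+2\varepsilon(t)/\gamma .$$
By (1), $Bq$ is $\alpha$-rigid, contradicting Lemma 2.1.

*Step 3.* Fix a unitary $b_0\in B$. The element $y=vb_0v^*\in B^{\mathcal U}$ commutes with $B$, and $\|\alpha_t(y)-y\|_2\to0$. By (2), Step 2 applies to $y-E_{M_1}(y)$ with $b'=b$. Thus $vBv^*\subset M_1$. Now Step 2 applies to $v-E_{M_1}(v)$ with $b'=vbv^*$, so $v\in M_1$.

Finally, suppose that an $\alpha$-rigid set of normalizers is not tight. It then contains elements $v_n$ with $\inf_n\|v_n-P_{F_n}v_n\|_2>0$ for some $F_n\uparrow\Gamma$. For a free ultrafilter on $\mathbb N$ this gives $(v_n)\notin M_1$, a contradiction. ∎

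The next lemma is the argument of Ioana, as simplified by Vaes, from the proof of [Io12a, Theorem 3.1].

**Lemma 3.2.** *Let $L=L_0\rtimes G$ be a separable tracial crossed product, with canonical unitaries $u_k$. For a family $\mathbf g=(g_i)$ in $G$, put $u_{\mathbf g}=(u_{g_i})\in L^{\mathcal U}$ and*
$$G_{\mathbf g}=\{k\in G:\ i\mapsto g_i^{-1}kg_i\text{ is constant on some set in }\mathcal U\}.$$
*Let $Q\subset eLe$ be a von Neumann subalgebra. If $Lu_{\mathbf g}L$ is not orthogonal to $Q'\cap(eLe)^{\mathcal U}$, then $Q\prec_LL_0\rtimes G_{\mathbf g}$.*

*Proof.* Let $E$ be the expectation onto $L_0\rtimes G_{\mathbf g}$. If $k\notin G_{\mathbf g}$, then $g_i^{-1}kg_i\to\infty$ along $\mathcal U$. Hence $E_L(u_{\mathbf g}^*zu_{\mathbf g})=E_L(u_{\mathbf g}^*E(z)u_{\mathbf g})$ for all $z\in L$. For a unitary $a\in Q$ and $x,x',y,y'\in L$, this gives
$$|\langle a\,xu_{\mathbf g}x'\,a^*,\ yu_{\mathbf g}y'\rangle|\le\|E(y^*ax)\|_2\,\|x'\|\,\|y'\|.$$

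If the conclusion fails, (F1) provides unitaries $a_n\in Q$ such that $a_n\xi a_n^*\to0$ weakly for every $\xi$ in $\mathcal K=\overline{\operatorname{span}}\,Lu_{\mathbf g}L$. The projection onto $\mathcal K$ is $L$-bimodular. So it maps $Q'\cap(eLe)^{\mathcal U}$ to vectors satisfying $a_n\xi a_n^*=\xi$, and these must be zero. This contradicts the hypothesis. ∎

## 4. Rigid subsets of $\Lambda$ are covered by abelian cosets

Put
$$d_t(h)=\tau(p)^{-1/2}\|\alpha_t(v_h)-v_h\|_2\qquad(h\in\Lambda).$$
Let $\mathcal S$ be the family of abelian subgroups $\Sigma<\Lambda$ such that $\{v_h:h\in\Sigma\}$ is tight. This family contains the trivial group and is closed under taking subgroups.

**Proposition 4.1.** *For every sequence $t_k>0$ there is an $m$ such that*
$$R_m=\{h\in\Lambda:\ d_{t_k}(h)\le2^{-k}\text{ for }k=1,\dots,m\}$$
*is covered by finitely many cosets $\Sigma h$ with $\Sigma\in\mathcal S$.*

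*Proof.* Otherwise, the sets $R_m$ and the complements of these cosets have the finite intersection property. So some ultrafilter $\mathcal U$ on $\Lambda$ contains every $R_m$ and no coset $\Sigma h$ with $\Sigma\in\mathcal S$.

Let $\mathbf h=(h)_{h\in\Lambda}$ and $v=(v_h)_{h\in\Lambda}\in N^{\mathcal U}$. Since $d_t$ is monotone in $t$, we have $\|\alpha_t(v)-v\|_2\to0$. Lemma 3.1 gives $v\in M_1$. So for some $g\in\Gamma$,
$$E_{A^{\mathcal U}}(v\,pu_g^*p)=E_{A^{\mathcal U}}(vu_g^*)\neq0 .$$
Thus $NvN$ is not orthogonal to $(Ap)^{\mathcal U}$, which commutes with $Ap$. By Lemma 3.2, $Ap\prec_NB\rtimes\Lambda_{\mathbf h}$. By (F4), $\Lambda_{\mathbf h}$ is nonamenable.

Choose a finitely generated nonamenable subgroup $\Omega<\Lambda_{\mathbf h}$, and let $C$ be its centralizer in $\Lambda$. There is $T\in\mathcal U$ on which $h\mapsto h^{-1}kh$ is constant for each generator $k$ of $\Omega$. For $h_1\in T$ we have $T\subset Ch_1$, so $Ch_1\in\mathcal U$.

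The algebra $L\Omega$ has no amenable direct summand. By (F5), $LC$ is $\alpha$-rigid. By Lemma 3.1, $\{v_h:h\in C\}$ is tight.

For each nonzero central projection $z\in LC$, the group $\{v_hz:h\in C\}$ is also tight. So $(LC)z\prec A$ by (F1). In particular, $(LC)z$ has a nonzero normal homomorphism into some $M_n(A)$. As $z$ is arbitrary, $LC$ is of type I.

A discrete group whose von Neumann algebra is of type I is virtually abelian [Ka69]. So $C$ has a finite-index subgroup $\Sigma\in\mathcal S$. One of the finitely many cosets of $\Sigma$ in $Ch_1$ belongs to $\mathcal U$, a contradiction. ∎

## 5. The fixed-point algebra of a tight abelian subgroup

**Lemma 5.1.** *If $\Sigma\in\mathcal S$, then almost every ergodic component of $\Sigma\curvearrowright(Y,\nu)$ has discrete spectrum.*

*Proof.* Take a compact metrizable model of $Y$ on which $\Lambda$ acts by homeomorphisms. Identify $L^2M$ with $L^2(X;\ell^2\Gamma)$ by sending $u_ga$ to $x\mapsto a(x)e_g$, where $(e_g)$ is the standard basis. Then $P_F$ acts in each fibre as the finite-rank projection onto $\ell^2F$.

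Left multiplication commutes with the right action of $A$. So the separable C\*-algebra generated by $C(Y)$ and $\{v_h:h\in\Sigma\}$ acts on $pL^2M$ as a direct integral of representations $\pi_x$ on subspaces $H_x\subset\ell^2\Gamma$.

*Step 1. For almost every $x$, the eigenvectors of $\Sigma$ span $H_x$.*

Let $r_x$ be the projection of $H_x$ onto the closed span of these eigenvectors. Fix $\xi=pu_g$ and a Følner sequence $(I_n)$ in $\Sigma$. Put
$$f_F(x)=\limsup_n\frac1{|I_n|}\sum_{h\in I_n}\|P_F\,\pi_x(v_h)\xi_x\|^2 .$$
Since $P_F$ has finite rank, Wiener's lemma shows that the corresponding averages for $(1-r_x)\xi_x$ tend to $0$. Therefore
$$f_F(x)\le\|r_x\xi_x\|^2\le\|\xi_x\|^2.$$

On the other hand, $\{v_h\xi:h\in\Sigma\}$ is tight. The reverse Fatou lemma gives $\sup_F\int f_F\,d\mu\ge\|\xi\|_2^2$. So $\sup_Ff_F(x)=\|\xi_x\|^2$ almost everywhere, and hence $r_x\xi_x=\xi_x$ almost everywhere. As $g$ varies, the vectors $\xi_x$ span $H_x$. This proves Step 1.

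*Step 2. Passing to $\nu$.*

By the Farrell–Varadarajan theorem [Var63], there is a Borel map $y\mapsto\nu_y$ into the ergodic $\Sigma$-invariant probability measures such that $m=\int\nu_y\,dm(y)$ for *every* $\Sigma$-invariant probability measure $m$ on $Y$.

Let $Y_d$ be the set of $y$ for which $\nu_y$ has discrete spectrum. This set is Borel, because the condition says that the spectral measures of a countable dense family in $C(Y)$ are purely atomic.

Fix $x$ as in Step 1 and a unit eigenvector $\zeta\in H_x$ with character $\chi$. The measure $m_\zeta$ defined by $f\mapsto\langle\pi_x(f)\zeta,\zeta\rangle$ is $\Sigma$-invariant. For $f\in C(Y)$ and $h\in\Sigma$,
$$\int (f\circ h^{-1})\,\bar f\,dm_\zeta=\overline{\chi(h)}\,\big\langle\pi_x(v_h)\pi_x(f)\zeta,\ \pi_x(f)\zeta\big\rangle .$$
By Step 1, the spectral measure of $f$ for $m_\zeta$ is concentrated on a countable set. It is the $m_\zeta$-average of the spectral measures of $f$ for the $\nu_y$. So almost all of those are concentrated on the same countable set. Thus $m_\zeta(Y\setminus Y_d)=0$.

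Since the eigenvectors span $H_x$, the projection-valued measure of $\pi_x|_{C(Y)}$ vanishes on $Y\setminus Y_d$. Finally, $\tau(p)\nu$ is the integral over $x$ of the measures defined by the fibres of the vector $p\in L^2M$. Hence $\nu(Y\setminus Y_d)=0$. ∎

**Lemma 5.2.** *Let $\Sigma\in\mathcal S$ and $Q=B^\Sigma\vee L\Sigma$. Then $B$ and $Q'\cap N$ lie in a common amenable von Neumann subalgebra of $N$.*

*Proof.* Let $\Sigma_1<\Sigma$ have finite index, and let $\Lambda_1$ be its centralizer in $\Lambda$. Let $\varphi:Y\to Z$ and $\varphi_1:Y\to Z_1$ be the ergodic decompositions for $\Sigma$ and $\Sigma_1$. Consider the equivalence relations
$$\mathcal T=\{(ky,y):k\in\Lambda_1,\ \varphi(ky)=\varphi(y)\},\qquad
\mathcal T_1=\{(ky,y):k\in\Lambda_1,\ \varphi_1(ky)=\varphi_1(y)\}.$$

The group $\Lambda_1$ permutes the ergodic components $\nu_z$, $z\in Z_1$. For almost every $z$, its stabilizer $\Lambda_z$ acts on $(Y,\nu_z)$ essentially freely, preserves the measure, and commutes with $\Sigma_1$.

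By Lemma 5.1 and ergodicity, $L^2(\nu_z)$ is a direct sum of one-dimensional eigenspaces of $\Sigma_1$. The group $\Lambda_z$ preserves each of them, so its commutators act trivially. By freeness, $\Lambda_z$ is abelian. Hence
$$L(\mathcal T_1)=\int_{Z_1}^\oplus L^\infty(Y,\nu_z)\rtimes\Lambda_z\;dz$$
is amenable.

The space $Z$ is the quotient of $Z_1$ by the finite group $\Sigma/\Sigma_1$. So each $\mathcal T$-class contains at most $[\Sigma:\Sigma_1]$ classes of $\mathcal T_1$. A finite-index extension of an amenable equivalence relation is amenable. Therefore
$$P_{\Sigma_1}:=L(\mathcal T)=(B^\Sigma)'\cap(B\rtimes\Lambda_1)$$
is amenable. These algebras contain $B$ and form an upward directed family as $\Sigma_1$ decreases. So they generate an amenable algebra $P$.

Now let $x=\sum_kx_kv_k\in Q'\cap N$. Since $x$ commutes with $B^\Sigma$, so does each $x_kv_k$. Since $x$ commutes with $L\Sigma$, the square-summable function $k\mapsto\|x_k\|_2$ is invariant under conjugation by $\Sigma$. So if $x_k\ne0$, then $k$ centralizes a finite-index subgroup $\Sigma_1<\Sigma$, and $x_kv_k\in P_{\Sigma_1}$. Thus $x\in P$. ∎

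**Proposition 5.3.** *Let $\Sigma\in\mathcal S$, and let $\Gamma_1<\Gamma$ be a subgroup on which $c$ is bounded. Then $B^\Sigma\nprec A\rtimes\Gamma_1$.*

*Proof.* Otherwise $B^\Sigma\prec A$, by Lemma 2.1. Take a nonzero $V=(V_1,\dots,V_n)$ and $\theta:B^\Sigma\to M_n(A)$ as in (F1).

The unitaries $v_hb$, with $h\in\Sigma$ and $b\in B^\Sigma$ unitary, form a group $\mathcal G$ that generates $Q=B^\Sigma\vee L\Sigma$. We have
$$v_hbV_j=\sum_iv_hV_i\,\theta(b)_{ij}.$$
Each set $\{v_hV_i:h\in\Sigma\}$ is tight, and $P_F$ is right $A$-modular. So $\mathcal GV_j$ is tight for every $j$.

Choose $j$ with $V_j\neq0$. All elements of $\mathcal GV_j$ have $2$-norm $\|V_j\|_2$. So no sequence $w_n\in\mathcal G$ satisfies $\|P_F(w_nV_j)\|_2\to0$ for all $F$. By (F1), $Q\prec A$.

By (F2), $A=A'\cap M\prec Q'\cap N$. Lemma 5.2 now contradicts (F4). ∎

## 6. Transfer of rigidity

Let $\Delta_0:N\to N\bar\otimes N$ be the comultiplication $\Delta_0(bv_h)=bv_h\otimes v_h$ of [PV10]. Since $M$ is a factor and $B$ is diffuse, there are partial isometries $w_1=p,w_2,\dots,w_r\in M$ with $w_i^*w_i\in B$ and $\sum_iw_iw_i^*=1$. Extend $\Delta_0$ to a unital $*$-homomorphism
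$$\Delta:M\to M\bar\otimes N,\qquad\Delta(x)=\sum_{i,j}(w_i\otimes p)\,\Delta_0(w_i^*xw_j)\,(w_j^*\otimes p).$$
Give $M\bar\otimes N\subset M\bar\otimes p\tilde Mp$ their normalized traces. Then $\Delta$ preserves the trace.

We have $\Delta(x)=\sum_hx^{(h)}\otimes v_h$, where the elements
$$x^{(h)}=\sum_{i,j}w_iE_B(w_i^*xw_jv_h^*)v_hw_j^*$$
are pairwise orthogonal and sum to $x$. For a unitary $x$, the formula $\kappa_x(h)=\|x^{(h)}\|_2^2$ defines a probability measure on $\Lambda$. For every subgroup $\Sigma<\Lambda$,
$$\kappa_x(\Sigma h)=\sum_{i,j}\|E_{B\rtimes\Sigma}(w_i^*xw_jv_h^*)\|_2^2. \tag{3}$$

Put $\Delta_t=(\mathrm{id}\otimes\alpha_t)\circ\Delta$ and $\ell_t(x)=\|\Delta_t(x)-\Delta(x)\|_2$. Then
$$\ell_t(x)^2=\sum_h\|x^{(h)}\|_2^2\,d_t(h)^2. \tag{4}$$
In particular, $\ell_t(x)$ decreases to $0$ as $t\downarrow0$. Call a set $W$ of unitaries of $M$ *$\Delta$-rigid* if $\sup_{x\in W}\ell_t(x)\to0$ as $t\to0$.

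**Lemma 6.1.** *If $W$ is $\Delta$-rigid, there are finitely many $\Sigma_j\in\mathcal S$, $y_j\in pM$ and $z_j\in Mp$ such that*
$$\sum_j\|E_{B\rtimes\Sigma_j}(y_jxz_j)\|_2^2\ge\tfrac23\qquad\text{for all }x\in W.$$

*Proof.* Choose $t_k>0$ with $\ell_{t_k}(x)\le4^{-k}$ for all $x\in W$. By (4) and Markov's inequality,
$$\kappa_x\{h:d_{t_k}(h)>2^{-k}\}\le4^{-k}.$$
Hence $\kappa_x(R_m)\ge2/3$ for all $m$ and all $x\in W$. Apply Proposition 4.1 and (3). ∎

**Proposition 6.2.**

1. *There is no infinite set $W\subset\Gamma$ such that $c$ is bounded on $W$ and $\{u_g:g\in W\}$ is $\Delta$-rigid.*
2. *If $A_0\subset A$ satisfies $A_0'\cap M=A$, then the unitary group of $A_0$ is not $\Delta$-rigid.*

*Proof.* (1) Suppose that such a set $W$ exists. Let $\mathbf g=(g_n)$ be a sequence of distinct elements of $W$, and let $\mathcal U$ be a free ultrafilter on $\mathbb N$.

By Lemma 6.1, there is $\Sigma\in\mathcal S$ such that $Mu_{\mathbf g}M$ is not orthogonal to $(B\rtimes\Sigma)^{\mathcal U}$. The latter algebra commutes with $B^\Sigma$. Lemma 3.2, applied now to $M=A\rtimes\Gamma$, gives
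$$B^\Sigma\prec A\rtimes\Gamma_{\mathbf g}.$$

Let $\xi$ be the weak limit of the bounded sequence $c(g_n)$ along $\mathcal U$. For $k\in\Gamma_{\mathbf g}$, there is $k'\in\Gamma$ with $kg_n=g_nk'$ for $\mathcal U$-almost all $n$. For these $n$,
$$c(k)+\lambda(k)c(g_n)=c(g_n)+\lambda(g_n)c(k').$$
Since $\lambda(g_n)\to0$ weakly, we obtain $c(k)=\xi-\lambda(k)\xi$. So $c$ is bounded on $\Gamma_{\mathbf g}$, contradicting Proposition 5.3.

(2) Otherwise Lemma 6.1 and (F1) give $A_0\prec B\rtimes\Sigma$ for some $\Sigma\in\mathcal S$. By (F2),
$$B^\Sigma=(B\rtimes\Sigma)'\cap N\prec A_0'\cap M=A.$$
This again contradicts Proposition 5.3. ∎

## 7. Proof of the Theorem

### Case (a)

The formula $\rho_t(g)\zeta=\Delta_t(u_g)\,\zeta\,\Delta(u_g)^*$ defines a unitary representation of $\Gamma$. So $\ell_t(u_g)^2=\|\rho_t(g)1-1\|_2^2$ is a conditionally negative definite function of $g$.

Enumerate $\Gamma$, and choose $t_k>0$ with $\ell_{t_k}(u_g)^2\le2^{-k}$ for the first $k$ elements $g$. Then
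$$\Psi(g)=\|c(g)\|^2+\sum_{k\ge1}k\,\ell_{t_k}(u_g)^2$$
is finite and conditionally negative definite.

On the set $\{\Psi\le R\}$, the cocycle $c$ is bounded, and $\ell_t(u_g)^2\le R/k$ for $0\le t\le t_k$. By Proposition 6.2(1), this set is finite. Thus $\Psi$ is proper and $\Gamma$ has the Haagerup property, contradicting (a).

### Case (b)

The maps $\Phi_t=\Delta^{-1}\circ E_{\Delta(M)}\circ\Delta_t$ on $M$ are unital, trace-preserving and completely positive. They satisfy
$$\|\Phi_t(x)-x\|_2\le\ell_t(x),\qquad\ell_t(x)^2=2\operatorname{Re}\langle x-\Phi_t(x),x\rangle .$$
By the first formula, $\Phi_t\to\mathrm{id}$ pointwise. By relative property (T), the convergence is uniform on the unit ball of $A_0$. By the second formula, the unitary group of $A_0$ is $\Delta$-rigid. This contradicts Proposition 6.2(2).

### A spectral gap estimate

For the last two cases we use Popa's spectral gap argument, in the form used by Ozawa–Popa [OP10]. Let $(\mathcal M\subset\tilde{\mathcal M},\theta_t)$ be either
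$$(M\subset\tilde M,\ \alpha_t|_M)\qquad\text{or}\qquad(M\bar\otimes N\subset M\bar\otimes p\tilde Mp,\ \Delta_t).$$
We regard $\theta_t$ also as an isometry $L^2M\to L^2\tilde{\mathcal M}$. Let $e$ be the projection onto $L^2\mathcal M$. By (1) and the orthogonality of the $x^{(h)}$, in both cases
$$\|\theta_t(x)-\theta_0(x)\|_2^2\le2\|(1-e)\theta_t(x)\|_2^2. \tag{5}$$

In both cases, the $M$-bimodule $\mathcal H=L^2\tilde{\mathcal M}\ominus L^2\mathcal M$, with $M$ acting through $\theta_0$, is weakly contained in the coarse bimodule. In the first case this is [Va13, Lemma 3.5].

The second case follows as in [Io12b, Lemma 2.2]. It suffices to consider the corner $\Delta(p)\mathcal H\Delta(p)$. By the first case, this corner is weakly contained in $L^2N\otimes(L^2N\otimes L^2N)$, with $N$ acting through $\Delta_0$. The left action of $\Lambda$ on the middle factor is a multiple of the regular representation. So this bimodule has the form $L^2N\otimes_B\mathcal L$ for a $B$-$N$-bimodule $\mathcal L$. It is weakly coarse because $B$ is amenable.

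Consequently, the representation $\operatorname{Ad}\theta_0(u_g)$ of $\Gamma$ on $\mathcal H$ is weakly contained in the regular representation.

**Lemma 7.1.** *Let $\Gamma_0<\Gamma$ be nonamenable, and let $\rho$ be a unitary representation of $\Gamma_0$ on $K$. Let $\eta_n\in L^2M\otimes K$ be almost invariant under $\operatorname{Ad}u_g\otimes\rho(g)$, $g\in\Gamma_0$. Assume that $\langle x\eta_n,\eta_n\rangle=\langle\eta_nx,\eta_n\rangle=\tau(x)$ for all $x\in M$. Then*
$$\varepsilon(t):=\limsup_n\|((1-e)\theta_t\otimes1)\eta_n\|\longrightarrow0\qquad(t\to0).$$

*Proof.* By Fell absorption and nonamenability, there are a finite set $S\subset\Gamma_0$ and $C>0$ with
$$\|\zeta\|\le C\sum_{g\in S}\|g\cdot\zeta-\zeta\|\qquad(\zeta\in\mathcal H\otimes K).$$
Here $g$ acts by $\operatorname{Ad}\theta_0(u_g)\otimes\rho(g)$.

Put $\zeta_n=(\theta_t\otimes1)\eta_n$. Applying the expectation onto $\theta_t(M)$ shows that $\|y\zeta_n\|=\|\zeta_ny\|=\|y\|_2$ for all $y\in\tilde{\mathcal M}$. Therefore
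$$\limsup_n\|g\cdot\zeta_n-\zeta_n\|\le2\|\theta_t(u_g)-\theta_0(u_g)\|_2 .$$
Since $e\otimes1$ commutes with the action,
$$\varepsilon(t)\le2C\sum_{g\in S}\|\theta_t(u_g)-\theta_0(u_g)\|_2\longrightarrow0.\qquad∎$$

### Case (c)

Weak compactness [OP10, Definition 3.1] provides unit vectors $\eta_n\in L^2(A_0\bar\otimes\bar A_0)_+$ with three properties:

* they are almost invariant under the diagonal action of $\Gamma_0$;
* both marginals of their vector states equal $\tau$;
* $\|(a\otimes\bar a)\eta_n-\eta_n\|\to0$ for every unitary $a\in A_0$.

Apply Lemma 7.1 with $K=L^2(\bar A_0)$ and $\theta_t=\Delta_t$. Write $\zeta_n=(\Delta_t\otimes1)\eta_n$, and abbreviate $e\otimes1$ to $e$.

Fix a unitary $a\in A_0$ and put $y=E_{\mathcal M}(\Delta_t(a))$. Then
$$e\,(\Delta_t(a)\otimes\bar a)\,e\,\zeta_n=e\,(y\otimes\bar a)\,\zeta_n .$$
The right side has norm at most $\|y\|_2$. The left side has norm at least $1-2\varepsilon(t)-o(1)$, because $(\Delta_t(a)\otimes\bar a)\zeta_n-\zeta_n\to0$. Hence $\|y\|_2\ge1-2\varepsilon(t)$. By (5),
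$$\ell_t(a)^2\le2(1-\|y\|_2^2)\le8\varepsilon(t).$$
This bound does not depend on $a$, which contradicts Proposition 6.2(2).

### Case (d)

By Day's convexity argument, there are probability measures $m_n$ on $\Gamma$ that tend to $0$ pointwise and are asymptotically invariant in $\ell^1$ under conjugation by $\Gamma_0$. Let $\rho$ be the conjugation representation on $\ell^2\Gamma$, and put
$$\eta_n=\sum_g m_n(g)^{1/2}\,u_g\otimes e_g,\qquad q_t(g)=\|\alpha_t(u_g)-u_g\|_2^2+\ell_t(u_g)^2 .$$
Lemma 7.1 and (5), applied to both choices of $\theta_t$, give
$$\lim_{t\to0}\ \limsup_n\sum_gm_n(g)\,q_t(g)=0 .$$

Choose $t_k>0$ for which this $\limsup$ is less than $8^{-k}$. By Markov's inequality, for each $j$ the set
$$W_j=\{g:\ q_{t_k}(g)\le2^{-k}\text{ for }k=1,\dots,j\}$$
has $m_n$-measure at least $2/3$ for large $n$. It is therefore infinite.

Choose distinct elements $g_j\in W_j$. Since $q_t$ decreases pointwise to $0$, we get $\sup_jq_t(g_j)\to0$ as $t\to0$. So $\{u_{g_j}\}$ is $\Delta$-rigid, and by (1) the sequence $c(g_j)$ is bounded. This contradicts Proposition 6.2(1).

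The standing assumption is thus false in all four cases, and the Theorem is proved. ∎

### Proof of the Corollary

(1) The group $\Gamma$ is nonamenable, so it has a weakly rigid free ergodic p.m.p. action [Io11, Theorem 4.3]. Write $A_0=L^\infty(X_0)$ for the corresponding subalgebra.

The condition $A_0'\cap M=A$ says that the map $X\to X_0$ separates $x$ from $gx$, for every $g\neq e$ and almost every $x$. This passes to extensions of the action. Relative property (T) passes to larger ambient algebras. So every ergodic extension is free and weakly rigid. Apply (b) to an ergodic joining of this action with the given one.

(2) By (a), the isomorphism can be chosen to carry $L^\infty(X)$ onto $L^\infty(Y)$. The actions are then orbit equivalent [Si55], and orbit equivalence preserves $\ell^2$-Betti numbers [Ga02]. ∎
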